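# Sharp and stable $L^p$ bounds for one-dimensional oscillatory integral operators with smooth phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sharp $L^2$ estimate of Phong–Stein, Rychkov and Greenblatt is stable under $C^N$-small perturbations of the phase. We also prove the sharp $L^p$ estimates, with the same stability, for smooth phases at every point of the Newton polygon outside an explicit exceptional set of low order. Finally, for $l\ge4$ we show that the single hypothesis $|\partial_x\partial_y^lS|\ge1$ gives the sharp decay $\lambda^{-1/(l+1)}$ on $L^{l+1}$, with a constant depending only on $l$.

## 1. Introduction

Let $S$ be a real phase, $\chi$ a smooth cutoff, and
$$T_\lambda f(x)=\int e^{i\lambda S(x,y)}\chi(x,y)f(y)\,dy,\qquad\lambda>0 .$$
Write $\mathbb N=\{1,2,\dots\}$. For $\mathcal A\subset\mathbb N^2$ put $\Gamma(\mathcal A)=\operatorname{conv}\mathcal A+[0,\infty)^2$. The *reduced Newton polygon* of a smooth phase is
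$$\Gamma(S)=\Gamma(\{\alpha\in\mathbb N^2:\partial^\alpha S(0)\ne0\}).$$
It is the Newton polygon of $S_{xy}$ translated by $(1,1)$. For $z=(a,b)\in(0,\infty)^2$ put $|z|=a+b$ and $p(z)=|z|/a$. We study the estimate
$$\|T_\lambda\|_{L^{p(z)}\to L^{p(z)}}\le C\lambda^{-1/|z|}.\tag{$E_z$}$$

If $\chi(0)\neq0$, the condition $z\in\Gamma(S)$ is necessary. Indeed, if it fails, choose $w\in(0,\infty)^2$ with $w\cdot z<1\le w\cdot\beta$ for all $\beta\in\Gamma(S)$. Modulo functions of one variable, $\lambda S$ is small on the rectangle $|x|\le c\lambda^{-w_1}$, $|y|\le c\lambda^{-w_2}$. Hence the norm is $\gtrsim\lambda^{-w\cdot z/|z|}$.

### Previous results

**$L^2$ bounds.** Let $(d,d)\in\partial\Gamma(S)$ and $\Delta=1/(2d)$, and let $\chi$ have small support. Phong and Stein [PS2] proved $\|T_\lambda\|_{2\to2}\lesssim\lambda^{-\Delta}$ for analytic $S$. For smooth $S$, the work of Seeger [Se] gives this up to a factor $\lambda^\varepsilon$. Rychkov [R1, R2] proved it for smooth $S$, except for a logarithmic loss in one family of phases. Greenblatt [G] removed that loss. These theorems concern one fixed phase.

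**$L^p$ bounds.** Xiao [X] proved $(E_z)$ for all $z\in\Gamma(S)$ when $S$ is a fixed *analytic* phase. A second proof is in [SXY].

**Uniform bounds.** Phong, Stein and Sturm [PSS] treated polynomials of bounded degree, with a logarithmic loss that they removed in $L^2$. Shi [Sh] removed it in $L^p$ for weighted homogeneous polynomials. Assuming only $|\partial_x\partial_y^lS|\ge1$ with $l\ge2$, Carbery, Christ and Wright [CCW] obtained the uniform decay $\lambda^{-1/(2l)}$ on $L^2$.

Xiao [X, §1] raised three questions about $(E_{(k,l)})$ under the hypothesis $|\partial_x^k\partial_y^lS|\ge1$.

1. Does it hold for smooth phases?
2. Does it hold uniformly if $C$ may depend on bounds for higher derivatives? This was asked even for analytic phases.
3. Does it hold with $C$ independent of everything else about $S$?

### New results

Call $z\in\Gamma$ *exceptional* if, possibly after interchanging the coordinates, either

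- $z$ is a vertex of $\Gamma$ equal to $(1,2)$ or $(1,3)$, or
- $\Gamma=(1,2)+[0,\infty)^2$ and $z=(a,2)$ with $1<a<2$.

Points of the diagonal are never exceptional. Let $\Sigma=[-1,1]^2$.

**Theorem A.** *Let $\mathcal A\subset\mathbb N^2$ be finite and let $z\in\Gamma(\mathcal A)$ be non-exceptional. There is $N=N(\mathcal A,z)$ with the following property. If $\operatorname{supp}\chi\subset\Sigma$ and*
$$\|S\|_{C^N(\Sigma)}\le M,\qquad|\partial^\alpha S|\ge1/M\ \text{ on }\Sigma\quad(\alpha\in\mathcal A),$$
*then $(E_z)$ holds with $C=C(\mathcal A,z,M,\chi)$.*

With $\mathcal A=\{(k,l)\}$ this answers questions 1 and 2 affirmatively for all $(k,l)$ other than $(1,2),(1,3),(2,1),(3,1)$. Taking $\mathcal A$ to be the set of vertices of $\Gamma(S_0)$ and rescaling gives the following.

**Corollary B.** *Let $S_0$ be smooth near $0$ and let $z\in\Gamma(S_0)$ be non-exceptional. There are a square $V$ centred at $0$, an integer $N$ and $\varepsilon>0$ such that, for each $\chi$ supported in $V$, $(E_z)$ holds with one constant for all $S$ with $\|S-S_0\|_{C^N(V)}<\varepsilon$. In particular, for every smooth $S_0$ with $\Gamma(S_0)\ne\emptyset$,*
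$$\sup_{\|S-S_0\|_{C^N(V)}<\varepsilon}\|T_\lambda\|_{2\to2}\le C\lambda^{-\Delta(S_0)} .$$

The case $S=S_0$, $p=2$ is the Rychkov–Greenblatt theorem, which we do not use. The main new tool is a fully uniform estimate.

**Theorem C.** *Let $l\ge2$, let $I,J$ be compact intervals, and let $S\in C^{l+1}(I\times J)$ be real with $|\partial_x\partial_y^lS|\ge1$. Then*
$$\Big\|\int_Je^{i\lambda S(\cdot,y)}f(y)\,dy\Big\|_{L^q(I)}\le C_{l,q}\,\lambda^{-1/q}\|f\|_{L^p(J)},\qquad\frac1p+\frac lq=1,$$
*for $q\ge4$ if $l=2$, for $q>4$ if $l=3$, and for $q\ge l+1$ if $l\ge4$.*

We call these $q$ *admissible*. The range $q\ge2l$, and so the case $l=2$, is the classical $TT^*$ argument. For $l\ge4$ the range is optimal, because the translation-invariant phase $(x-y)^{l+1}$ forces $q\ge p$. The endpoint $p=q=l+1$ answers question 3 affirmatively for $(1,l)$ and $(l,1)$ with $l\ge4$.

The proof allows terms of lower order in $y$ to be merely measurable in $x$. It therefore also gives, for the same $p,q$,
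$$\Big\|\sup_{t\in\mathbb R^{l-1}}\Big|\int e^{i(xy^l+t_{l-1}y^{l-1}+\dots+t_1y)}f(y)\,dy\Big|\Big\|_{L^q_x(\mathbb R)}\lesssim\|f\|_p.\tag{1}$$

**What is not proved.** At exceptional points we obtain $(E_z)$ only with a loss $\lambda^\varepsilon$, by Lemma 6. At $(1,2)$ there is a known difficulty. Suppose Theorem A held there. Apply it to $xy^2+\delta A(x)y$ on $|y|\le\delta$, with $A$ an arbitrary smooth function and $\delta$ small. Rescaling would give (1) with $l=2$ and $p=q=3$. This is an endpoint form of the maximal extension conjecture in the plane, which Wu [W] proved for $q>18/5$.

**Sources of ideas.** Section 2 uses the broad–narrow principle of Bourgain and Guth [BG], and divided differences as in [CCW]. The stopping time in Lemma 7 follows the programme of [PS1] and [R2, Chapter 5]. Rescaling a perturbed phase until it becomes less singular is an idea familiar from Karpushkin's work [K].

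## 2. Proof of Theorem C

Replace $S$ by $-S$ if necessary and put $\Phi(x,y)=\lambda S(x/\lambda,y)$. Extend $\Phi(x,\cdot)$ beyond each endpoint of $J$ by its Taylor polynomial of degree $l$. Then
$$\partial_y^l\Phi(x,y)-\partial_y^l\Phi(x',y)\ge x-x'\qquad(x>x',\ y\in\mathbb R).\tag{2}$$
This is the only property of $\Phi$ that we use. The variable $x$ ranges over a bounded interval, and no constant will depend on that interval. Put $Tf(x)=\int e^{i\Phi(x,y)}f(y)\,dy$. We must show $\|Tf\|_q\lesssim\|f\|_p$ for compactly supported $f$.

Condition (2) is invariant under the rescaling
$$\Phi(x,y)\mapsto\Phi(D^{-l}x,\,y_0+Dy).\tag{3}$$

By van der Corput's lemma the kernel of $TT^*$ is $O(|x-x'|^{-1/l})$. The Hardy–Littlewood–Sobolev inequality gives the case $q=2l$. Interpolation with the trivial $L^1\to L^\infty$ bound always allows us to increase $q$. It remains to treat $l=3$ with $4<q<6$, and $l\ge4$ with $q=l+1$.

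### 2.1. A multilinear van der Corput lemma

Intervals are *$\sigma$-separated* if their mutual distances are at least $\sigma$. Put
$$\gamma_m=\min\Big\{\sum_{i=1}^m\frac1{r_i}:\ r_i\in\mathbb N,\ \sum_{i=1}^m r_i\le l+m-1\Big\}\ \ge\ \frac{m^2}{l+m-1}.$$

**Lemma 1.** *Let $Q^{(l)}\ge h>0$ on $[0,1]$. Let $\tau_1,\dots,\tau_m\subset[0,1]$ be $\sigma$-separated intervals, and suppose $\rho_i=|\int_{\tau_i}e^{iQ}|>0$.*

(a) *Each $\tau_i$ contains an interval $\omega_i$ of length $\gtrsim\rho_i$ on which $|Q'|\lesssim1/\rho_i$.*

(b) *If $n_i\ge0$ are integers with sum $l$, then $c\sigma^lh\le\max_{i:\,n_i\ge1}\rho_i^{-n_i}$, where $c=c(l)>0$.*

(c) *$\prod_i\rho_i\lesssim(\sigma^lh)^{-\gamma}$ for $0\le\gamma\le\gamma_m$.*

*Proof.* (a) Split $\tau_i$ into at most $l-1$ intervals on which $Q'$ is monotone. By the first derivative test, the set where $|Q'|>C/\rho_i$ contributes at most $\rho_i/2$ to the integral if $C=C(l)$ is large. Its complement has measure at least $\rho_i/2$ and consists of at most $l-1$ intervals.

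(b) Choose $n_i$ equally spaced points in $\omega_i$, and call all the chosen points $y_1,\dots,y_l$. The mean value theorem for divided differences gives
$$\frac h{(l-1)!}\le\sum_j\frac{Q'(y_j)}{\prod_{j'\ne j}(y_j-y_{j'})}.$$
A term with $y_j\in\omega_i$ is $O(\sigma^{-l}\rho_i^{-n_i})$.

(c) Let $H=c\sigma^lh$. Since $\rho_i\le1$, we may assume $H>1$. Let $r_i\ge1$ be the least integer with $\rho_i^{-r_i}\ge H$. It exists by (b) with $n_i=l$. If $\sum(r_i-1)\ge l$, we could choose $n_i\le r_i-1$ with sum $l$, contradicting (b). So $\sum r_i\le l+m-1$, and $\prod\rho_i\le H^{-\sum1/r_i}\le H^{-\gamma}$. ∎

Given intervals $\tau_i$, write
$$K_i(x,x')=\int_{\tau_i}e^{i(\Phi(x,y)-\Phi(x',y))}\,dy.$$

**Lemma 2.** *Let $f_1,\dots,f_m$ be supported in $\sigma$-separated intervals $\tau_i\subset[0,1]$. If $0<\gamma\le\gamma_m$ and $\gamma<1$, then*
$$\Big|\Big\{\prod_i|Tf_i|\ge t\Big\}\Big|\lesssim\sigma^{-l}\Big(t^{-1}\prod_i\|f_i\|_2\Big)^{2/\gamma}.$$

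*Proof.* Normalize $\|f_i\|_2=1$ and call the set $E$. Integrate $\prod Tf_i$ over $E$ against the conjugate of its sign, and apply Cauchy–Schwarz on $\tau_1\times\dots\times\tau_m$. By Lemma 1(c),
$$t^2|E|^2\le\iint_{E\times E}\prod_i|K_i|\lesssim\sigma^{-l\gamma}\iint_{E\times E}|x-x'|^{-\gamma}\lesssim\sigma^{-l\gamma}|E|^{2-\gamma}.\qquad∎$$

### 2.2. A pointwise inequality, and the case $l=3$

Let $\mathcal T$ be the family of intervals that are unions of three or four consecutive dyadic intervals of equal length, called *cells*. Let $\tau^-,\tau^+$ be the two end cells of $\tau\in\mathcal T$. Their distance is at least $|\tau|/3$. Deleting either one leaves a member of $\mathcal T$, since two cells are four cells of the next generation. Members of $\mathcal T$ of a given length have bounded overlap.

Fix $s\in\{2,3\}$ and define, with $0/0=0$,
$$A_\tau=\Big(\frac1{|\tau|}\int_\tau|f|^s\Big)^{1/s},\qquad\theta_\tau(x)=\frac{\min_\pm|T(f1_{\tau^\pm})(x)|}{|\tau|A_\tau}\in[0,1].$$
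Write $\mathcal M_sf=(\mathcal M|f|^s)^{1/s}$, where $\mathcal M$ is the uncentred Hardy–Littlewood maximal operator. Fix $\tau_0\in\mathcal T$ containing the support of $f$. We claim that for $0<\varepsilon<1$,
$$|Tf(x)|\lesssim_\varepsilon\sup_{\tau\in\mathcal T,\ \tau\subset\tau_0}|\tau|A_\tau\,\theta_\tau(x)^{1-\varepsilon}.\tag{4}$$

Call the supremum $H$. Obtain $\tau_{n+1}$ from $\tau_n$ by deleting an end cell that attains the minimum in $\theta_{\tau_n}(x)$. The numbers $W_n=|\tau_n|A_{\tau_n}$ satisfy $W_{n+1}\le(3/4)^{1/2}W_n$. The deleted cells exhaust $\tau_0$ up to a null set. Therefore
$$|Tf(x)|\le\sum_nW_n\theta_{\tau_n}(x)\le\sum_n\min\big(W_n,\ H(H/W_n)^{\varepsilon/(1-\varepsilon)}\big)\lesssim_\varepsilon H,$$
which is (4).

Now let $l=3$ and $4<q_0<q<6$, so that $2<p<q$ and $q-3=q/p$. Take $s=2$ and $\|f\|_p=1$. Rescaling by (3), Lemma 2 with $m=2$ and $\gamma=4/q_0$ gives
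$$|\{\theta_\tau\ge\theta\}|\lesssim|\tau|^{-3}\theta^{-q_0}.$$
Choose $\varepsilon$ with $(1-\varepsilon)q>q_0$. By (4),
$$\|Tf\|_q^q\lesssim\sum_\tau|\tau|^{q/p}A_\tau^q=\int\sum_{\tau\ni y}|\tau|^{q/p-1}A_\tau^q\,dy .$$
For $y\in\tau$ we have $A_\tau\le\min(\mathcal M_2f(y),|\tau|^{-1/p})$. Summing two geometric series bounds the integrand by $C\,\mathcal M_2f(y)^p$. Since $p>2$, the integral is $O(1)$. This proves the case $l=3$.

### 2.3. A gain from three intervals

For the rest of Section 2, let $l\ge4$ and $p=q=l+1$. In this subsection $\tau_1,\tau_2,\tau_3\subset[0,1]$ are $\sigma$-separated, and $X\lessapprox Y$ means $X\le C\sigma^{-C}Y$ with $C=C(l)$. The next lemma is needed only for $l=5$.

**Lemma 3.** *Let $l=5$. If $x,x',x''$ are at mutual distances at least $H\ge1$, then*
$$|(K_1K_3)(x,x')|\,|(K_2K_3)(x',x'')|\,|(K_1K_3)(x'',x)|\lessapprox H^{-25/12}.$$

*Proof.* Order the points as $x_1<x_2<x_3$. For each pair $e=jk$ with $j<k$, put $Q_e=\Phi(x_k,\cdot)-\Phi(x_j,\cdot)$. Then $Q_e^{(5)}\ge H$ and $Q_{13}=Q_{12}+Q_{23}$. The factor belonging to $e$ is
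$$\Big|\int_{\tau_{i(e)}}e^{iQ_e}\Big|\,\Big|\int_{\tau_3}e^{iQ_e}\Big|,$$
where the labels $i(e)\in\{1,2\}$ are not all equal. Let $\rho$ be the smallest of the six moduli. We may assume $\rho>0$.

Lemma 1(a) gives intervals $\omega_e\subset\tau_{i(e)}$ and $\omega_e'\subset\tau_3$ of length $\gtrsim\rho$ on which $|Q_e'|\lesssim1/\rho$. Let $P$ be the cubic interpolating $Q_e'$ at their four endpoints $y_1,\dots,y_4$. Lagrange's formula gives $|P|\lesssim\sigma^{-2}\rho^{-2}$ on $[0,1]$. Moreover
$$Q_e'(y)=P(y)+\frac{Q_e^{(5)}(\xi_y)}{24}\prod_{j=1}^4(y-y_j)$$
for some $\xi_y\in[0,1]$. The product is nonnegative outside $\omega_e\cup\omega_e'$, and it is at least $\sigma^4$ on $\tau_{3-i(e)}$. Hence
$$Q_e'\ge-C\sigma^{-2}\rho^{-2}\ \text{ on }[0,1],\qquad Q_e'\ge\frac{H\sigma^4}{24}-C\sigma^{-2}\rho^{-2}\ \text{ on }\tau_{3-i(e)}.$$

One of the pairs $12$, $23$ has a label different from $i(13)$. Evaluating $Q_{13}'=Q_{12}'+Q_{23}'$ at a point of $\omega_{13}$ therefore gives $H\lessapprox\rho^{-2}$.

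Let $\rho\tilde\rho$ be the factor containing $\rho$. Lemma 1(b) with exponents $1$ and $4$ gives $\rho\lessapprox H^{-1}$ or $\tilde\rho\lessapprox H^{-1/4}$. In either case $\rho\tilde\rho\lessapprox H^{-3/4}$. The other two factors are each $\lessapprox H^{-2/3}$ by Lemma 1(c). ∎

**Lemma 4.** *There is $q_1=q_1(l)<l+1$ with the following property. If $f_i$ is supported in $\tau_i$, $\|f_i\|_2\le1$ and $0<\theta\le1$, then the set $E=\{\min_{i\le3}|Tf_i|\ge\theta\}$ satisfies $|E|\lessapprox\theta^{-q_1}$.*

*Proof.* For $l=4$, use Lemma 2 with $m=2$ and $\gamma=\gamma_2=5/6$. This gives $q_1=24/5$. For $l\ge6$, use it with $m=3$ and
$$\frac6{l+1}<\gamma<\min\Big(1,\frac9{l+2}\Big).$$
This gives $q_1=6/\gamma$.

Let $l=5$. We may assume $L=|E|\ge1$. On $E$ put $c_i=\theta/Tf_i$, so that $|c_i|\le1$. For $j=1,2$ define $V_j:L^2(\tau_j\times\tau_3)\to L^2(E)$ by
$$V_jF(x)=c_j(x)c_3(x)\iint e^{i\Phi(x,y)+i\Phi(x,y')}F(y,y')\,dy\,dy',$$
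and let $G_j=V_jV_j^*$. Since $V_j(f_j\otimes f_3)$ is the constant $\theta^2$,
$$\langle G_jg,g\rangle=\|V_j^*g\|_2^2\ge\theta^4|\langle g,1\rangle|^2\qquad(g\in L^2(E)).\tag{5}$$
The kernel of $G_j$ is bounded by $|K_jK_3|\lessapprox|x-x'|^{-2/3}$.

Put $H_1=L^{0.99}$ and $H_2=L^{0.98}$. Let $G_j'$ be the self-adjoint operator obtained by restricting the kernel of $G_j$ to $|x-x'|>H_j$. Then
$$\|G_j-G_j'\|\lessapprox H_j^{1/3},\qquad\|G_1'\|_{HS}^2\lessapprox LH_1^{-1/3}.$$

If $\|G_1-G_1'\|\ge\theta^4L/2$, then $\theta^{12}\lessapprox L^{-2.01}$.

Otherwise (5) gives $\langle G_1'1,1\rangle\ge\theta^4L^2/2$, so $\|G_1'1\|_2^2\ge\theta^8L^3/4$. Apply (5) for $G_2$ to $g=G_1'e_n$, and sum over an orthonormal basis $(e_n)$. This gives
$$\tfrac14\theta^{12}L^3\le\operatorname{tr}(G_1'G_2G_1')\le\|G_2-G_2'\|\,\|G_1'\|_{HS}^2+|\operatorname{tr}(G_1'G_2'G_1')|.$$
The last trace is an integral over $E^3$, and it is $\lessapprox L^3H_2^{-25/12}$ by Lemma 3. Thus
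$$\theta^{12}\lessapprox L^{-2-1/300}+L^{-49/24}.$$
In both cases the lemma holds with $q_1=12/(2+1/300)<6$. ∎

### 2.4. The endpoint

**Lemma 5.** *There is $\kappa=\kappa(l)\in(0,1)$ with the following property. Let $\tau^-,\tau^+\subset[0,1]$ be $\frac13$-separated intervals of length at least $\frac14$. Let $f_\pm$ be supported in $\tau^\pm$ with $\|f_\pm\|_3\le1$. For $0<\theta\le1$ put $E=\{\min_\pm|Tf_\pm|\ge\theta\}$. Then*
$$|E|\lesssim\theta^{-p+\kappa},\qquad\|Th\|_{L^2(E)}^2\lesssim\theta^{2-p+\kappa}\|h\|_2^2\quad\text{for all }h\in L^2(\tau^+).$$

*Proof.* Cut $\tau^-$ into $n$ equal intervals $\omega$, and put $f_\omega=f_-1_\omega$. Then $\|f_\omega\|_2\le n^{-1/6}$ and $\sum\|f_\omega\|_2^2\le1$. For $x\in E$ choose $\omega_0$ maximizing $|Tf_\omega(x)|$.

By Lemma 2 with $m=2$ and $\gamma=4/p$, the points with $|Tf_{\omega_0}(x)|\ge\theta/6$ form a set of measure
$$\lesssim\theta^{-p}\sum_\omega\|f_\omega\|_2^{p/2}\le\theta^{-p}n^{-1/12}.$$
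Here we used $p\ge5$.

At any other point of $E$, the interval $\omega_0$ and its neighbours contribute less than $\theta/2$ to $Tf_-(x)$. So some other $\omega$ satisfies $|Tf_{\omega_0}(x)|\ge|Tf_\omega(x)|\ge\theta/(2n)$. Apply Lemma 4 to $\omega_0,\omega,\tau^+$ and sum over the pairs $\omega_0,\omega$. These points form a set of measure $\lesssim n^C\theta^{-q_1}$.

Taking $n$ comparable to a small power of $1/\theta$ gives $|E|\lesssim\theta^{-p+5\kappa}$ for some $\kappa\in(0,1)$.

Now let $\|h\|_2=1$. Lemma 2 applied to $f_-$ and $h$ gives
$$|\{x\in E:|Th(x)|>t\}|\lesssim\min\big(|E|,(\theta t)^{-p/2}\big).$$
Integrating against $t\,dt$ yields $\|Th\|_{L^2(E)}^2\lesssim\theta^{-2}|E|^{1-4/p}\lesssim\theta^{2-p+\kappa}$. ∎

We now prove $\|Tf\|_p\lesssim\|f\|_p$. Use (4) with $s=3$ and $\varepsilon=\kappa/(2p)$. For each $x$ with $Tf(x)\neq0$, choose measurably an interval $\tau(x)$ attaining at least half the supremum.

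Fix dyadic numbers $\theta\le1$ and $A>0$, and consider only those $\tau$ with $A\le A_\tau<2A$. The sets
$$E_\tau=\{x:\tau(x)=\tau,\ \theta\le\theta_\tau(x)<2\theta\}$$
are pairwise disjoint. For each length $D$ define
$$U_Dh=D^{(l-1)/2}\sum_{|\tau|=D}1_{E_\tau}\,T(h1_{\tau^+}),\qquad U=\sum_DU_D .$$
Lemma 5, rescaled by (3), and the bounded overlap give
$$|E_\tau|\lesssim\theta^{-p}|\tau|^{-l},\qquad\|U_D\|_{2\to2}^2\lesssim\theta^{2-p+\kappa}.\tag{6}$$

Let $D<D'$. The kernel of $U_DU_{D'}^*$ vanishes unless $\tau(x)$ meets $\tau(x')$. By van der Corput's lemma it is
$$O\big((DD')^{(l-1)/2}\min(D,|x-x'|^{-1/l})\big).$$
For fixed $x$, (6) confines $x'$ to a set of measure $\lesssim\theta^{-p}D'^{-l}$. For fixed $x'$, it confines $x$ to a set of measure $\lesssim\theta^{-p}(D'/D)D^{-l}$. Apply Schur's test, using the bound $D$ in the first integral and $|x-x'|^{-1/l}$ in the second:
$$\|U_DU_{D'}^*\|^2\lesssim\theta^{-2p}(DD')^{l-1}\cdot DD'^{-l}\cdot\big((D'/D)D^{-l}\big)^{1-1/l}=\theta^{-2p}(D/D')^{1/l}.$$
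The $U_D$ have mutually orthogonal ranges. Combining the last bound with (6), we obtain
$$\|U\|^2\le\sup_D\sum_{D'}\|U_DU_{D'}^*\|\lesssim\theta^{2-p+\kappa}\log(2/\theta).$$

Apply this to $h=f1_{\{\mathcal M_3f\ge A\}}$, which equals $f$ on every $\tau$ under consideration. On $E_\tau$ we have $|Uh|\ge\theta A|\tau|^{p/2}$. Hence
$$\sum_\tau|\tau|^p|E_\tau|\lesssim\theta^{-p+\kappa}\log(2/\theta)\,A^{-2}\int_{\{\mathcal M_3f\ge A\}}|f|^2 .$$
On $E_\tau$ we also have $|Tf|^p\lesssim|\tau|^pA^p\theta^{p-\kappa/2}$. Summing over $\theta$ and $A$ gives
$$\|Tf\|_p^p\lesssim\sum_\theta\theta^{\kappa/2}\log\frac2\theta\ \sum_AA^{p-2}\int_{\{\mathcal M_3f\ge A\}}|f|^2\lesssim\int|f|^2(\mathcal M_3f)^{p-2}\lesssim\|f\|_p^p,$$
since $p>3$. Theorem C is proved. ∎

## 3. Proof of Theorem A

### 3.1. Preliminaries

For a rectangle $R=I\times J$, let $\mathcal N_p(\Phi;R)$ be the $L^p(J)\to L^p(I)$ norm of the operator with kernel $e^{i\Phi}$. Put $\mathcal N_p(\Phi)=\mathcal N_p(\Phi;\Sigma)$, which is at most $2$. Let $[S]_N$ be the maximum of $\sup_\Sigma|\partial^\beta S|$ over $\beta\in\mathbb N^2$ with $|\beta|\le N$. Only mixed derivatives enter this seminorm.

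We use the following elementary facts.

* **(F1)** $\mathcal N_p(\Phi;R)$ increases with $R$. It is unchanged by $\Phi\mapsto\pm\Phi+a(x)+b(y)$. Interchanging $x$ and $y$ replaces $p$ by $p'$.
* **(F2)** Rescaling a rectangle with half-sides $\delta_1,\delta_2$ to $\Sigma$ produces the factor $\delta_1^{1/p}\delta_2^{1/p'}$.
* **(F3)** An amplitude that is bounded in $C^3$ after this rescaling costs only a constant. To see this, extend it and expand it in a Fourier series.
* **(F4)** Suppose the kernels of operators $T_R$ are supported in rectangles $R$, and each horizontal or vertical line meets at most $K$ of these. Then $\|\sum T_R\|_{p\to p}\le K\sup\|T_R\|_{p\to p}$, by Hölder's inequality.
* **(F5)** After subtracting $S(x,0)+S(0,y)-S(0,0)$, the phase $S$ extends to $\mathbb R^2$ with $C^{N-1}$ norm $O([S]_N)$.

We also quote two results.

**Operator van der Corput lemma** ([PS2]; see [R2, Lemma 2.3]). Let the amplitude $\psi$ be supported in $I\times J$. Suppose that on this rectangle $|S_{xy}|\ge\mu$, and that for $n=0,1,2$,
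$$|\partial_y^n\psi|\le K|J|^{-n},\qquad|\partial_y^nS_{xy}|\le K\mu|J|^{-n}.$$
Then the operator with kernel $e^{i\lambda S}\psi$ has $L^2$ norm at most $C_K(\lambda\mu)^{-1/2}$. No regularity of $\psi$ in $x$ is involved.

**Polynomial phases** ([PSS]; see also [X, §1]). Let $\alpha\in\mathbb N^2$, and let $P$ be a real polynomial with $|\partial^\alpha P|\ge1$ on a rectangle $R\subset[0,1]^2$. Then
$$\mathcal N_{p(\alpha)}(\lambda P;R)\le C\lambda^{-1/|\alpha|}\log^{3/2}(2+\lambda),\tag{7}$$
where $C$ depends only on $\alpha$ and $\deg P$.

**Definition.** A point $z$ is *good for $\mathcal A$* if there is $N$ such that, for every $M$,
$$\mathcal N_{p(z)}(\lambda S)\le C_M\lambda^{-1/|z|}\qquad(\lambda>0)\tag{8}$$
whenever $S\in C^N(\Sigma)$, $[S]_N\le M$, and $|\partial^\alpha S|\ge1/M$ on $\Sigma$ for all $\alpha\in\mathcal A$.

The bound (8) is trivial for $\lambda\le1$. By (F3), it suffices to prove that non-exceptional points of $\Gamma(\mathcal A)$ are good. Implicit constants may now depend on $M$. We record two principles.

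**Interpolation.** Let $z=\sum t_iz_i+(u,v)$, where $t_i,u,v\ge0$ and $\sum t_i=1$. Apply Riesz–Thorin to the bounds at the $z_i$ and to the trivial $L^1$ and $L^\infty$ bounds. The weights $t_i|z_i|/|z|$, $u/|z|$, $v/|z|$ give the bound at $z$. So the good points form a convex set, closed under increasing either coordinate.

**Localization.** Suppose $z$ is good for each of finitely many sets $\mathcal A_i$. Then, for large $N$, (8) holds whenever $[S]_N\le M$ and at each point of $\Sigma$ there is an $i$ with $\min_{\alpha\in\mathcal A_i}|\partial^\alpha S|\ge1/M$. To see this, cut $\Sigma$ into $O_M(1)$ equal squares, on each of which one $i$ works with lower bound $1/(2M)$, and rescale.

### 3.2. Interior points and edges

**Lemma 6.** *Interior points of $\Gamma(\mathcal A)$ are good for $\mathcal A$.*

*Proof.* Let $\alpha\in\mathcal A$, $\lambda\ge1$ and $N>|\alpha|$. By (F5), at the cost of one derivative, we may assume $\|S\|_{C^N}\lesssim1$. Cut $\Sigma$ into $O(\lambda^{2/N})$ squares of side at most $c\lambda^{-1/N}$. On each, let $P$ be the Taylor polynomial of $S$ of degree $N-1$ at the centre.

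If $c$ is small, then $|\partial^\alpha P|\ge1/(2M)$ on the square, and $e^{i\lambda(S-P)}$ is an amplitude as in (F3). Apply (7) and sum over the squares. For any $\varepsilon>0$ and sufficiently large $N$ we get
$$\mathcal N_{p(\alpha)}(\lambda S)\lesssim\lambda^{-1/|\alpha|+\varepsilon}.$$
By interpolation, the same bound holds with $\alpha$ replaced by any point of $\Gamma(\mathcal A)$. If $z$ is interior, apply it to $tz\in\Gamma(\mathcal A)$ for some $t<1$. Since $p(tz)=p(z)$, a small $\varepsilon$ gives (8). ∎

**Lemma 7.** *Let $\alpha=(k,l)$ and $\alpha'=(k',l')$ be in $\mathbb N^2$, with $k<k'$ and $l>l'$. Every point $z$ of the open segment joining them is good for $\{\alpha,\alpha'\}$.*

*Proof.* Put $w=(l-l',k'-k)$ and $d=w\cdot\alpha=w\cdot\alpha'=w\cdot z$. The set $\mathcal B=\{\beta\in\mathbb N^2:w\cdot\beta<d\}$ is finite. For each $\beta\in\mathcal B$, the point $z$ is interior to $\Gamma(\{\alpha,\alpha',\beta\})$. Fix $t<1$ such that $tz$ is interior to all these polygons, and take $N$ large.

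The boxes of generation $n$ are obtained by cutting $\Sigma$ into congruent rectangles with half-sides $2^{-nw_1},2^{-nw_2}$. For such a box $R$ with centre $(x_R,y_R)$, put
$$S_R(u)=2^{nd}S(x_R+2^{-nw_1}u_1,\ y_R+2^{-nw_2}u_2),\qquad u\in\Sigma .$$
Then $|\partial^\alpha S_R|,|\partial^{\alpha'}S_R|\ge1/M$. Also $|\partial^\beta S_R|\le M$ for $\beta\in\mathbb N^2\setminus\mathcal B$ with $|\beta|\le N$.

Let $\mu_n=\lambda2^{-nd}$. Start from $\Sigma$. Stop at a box $R$ of generation $n$ if $\mu_n\le1$, or if $\max_{\beta\in\mathcal B}|\partial^\beta S_R|\ge1$ everywhere on $\Sigma$. Otherwise pass to the children of $R$. The stopped boxes form a finite partition of $\Sigma$.

*Derivative bounds.* If $R$ is subdivided, then all $\partial^\beta S_R$ with $\beta\in\mathcal B$ have modulus less than $1$ at some point. The mean value theorem and descending induction on $|\beta|$ give $[S_R]_N\lesssim1$. Passing to a child costs at most a factor $2^d$. So $[S_R]_N\lesssim1$ for all stopped boxes.

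*One box.* By (F2),
$$\mathcal N_{p(z)}(\lambda S;R)=\lambda^{-1/|z|}\mu_n^{1/|z|}\mathcal N_{p(z)}(\mu_nS_R).$$
If $\mu_n\le1$, this is $O(\lambda^{-1/|z|})$. If $R$ is stopped and $\mu_n>1$, apply Lemma 6 and localization at the point $tz$. They give the bound $C\lambda^{-1/|z|}\mu_n^{-\delta}$, where $\delta=(1/t-1)/|z|>0$.

*One generation.* On a stopped box of generation $n$, the derivative bounds give $|\partial^{(k,l-1)}S|\lesssim2^{-nw_2}$. Note that $(k,l-1)\in\mathbb N^2$. The $y$-derivative of $\partial^{(k,l-1)}S$ has modulus at least $1/M$. Hence a vertical line meets only $O(1)$ such boxes. The same argument with $\partial^{(k'-1,l')}S$ applies to horizontal lines.

By (F4), each generation satisfies the same bound as one box. At most one generation with $\mu_n\le1$ occurs, and $\sum_{\mu_n>1}\mu_n^{-\delta}\lesssim1$. ∎

**Lemma 8.**

(a) *If $l\ge2$ and $q<\infty$ is admissible, then $(q-l,l)$ and $(1,q-1)$ are good for $\{(1,l)\}$.*

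(b) *The point $(1,1)$ is good for $\{(1,1)\}$.*

(c) *For $b>2$, the point $(1,b)$ is good for $\{(1,2)\}$.*

*Proof.* (a) In Theorem C we have $p\le q$. On $\Sigma$, Hölder's inequality therefore gives the bound $C\lambda^{-1/q}$ on both $L^p$ and $L^q$.

For (b) and (c), extend $S$ by (F5) to a slightly larger square on which the lower bound persists, halved. Insert a smooth cutoff supported there and equal to $1$ on $\Sigma$. Part (b) is then the operator van der Corput lemma.

For (c), let $F=S_{xy}$, so that $|F_y|\gtrsim1$, and let $p=1+b>3$. Decompose the operator as $\sum_\mu T^\mu$ over dyadic $\mu\lesssim1$, using smooth cutoffs $\psi(F/\mu)$ supported in $\mu/2\le|F|\le2\mu$. Then $\|T^\mu\|_{\infty\to\infty}\lesssim\mu$.

Split $T^\mu$ by a smooth partition of unity in $y$ into intervals $J$ of length $c\mu$, with centres $y_J$. Fix $\varepsilon>0$ and take $N$ large. For each $J$, apply Taylor's theorem to $F(\cdot,y_J)$. It cuts the $x$-range into $O(\mu^{-\varepsilon})$ intervals, on each of which $|F(x,y)-P(x)|\le\mu/8$ for $y\in J$, with $P$ a polynomial of bounded degree.

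The piece of $T^\mu$ belonging to $J$ is supported where $\mu/4\le|P|\le4\mu$. This set is a union of $O(\mu^{-\varepsilon})$ disjoint intervals $I$. On each $I\times J$ we have $|F|\approx\mu$, and the operator van der Corput lemma gives the bound $C(\lambda\mu)^{-1/2}$.

A horizontal line meets $O(\mu^{-\varepsilon})$ of these rectangles. A vertical line meets $O(1)$, since $|F_y|\gtrsim1$. By (F4), $\|T^\mu\|_{2\to2}\lesssim\mu^{-\varepsilon}(\lambda\mu)^{-1/2}$. Interpolation gives
$$\|T^\mu\|_{p\to p}\lesssim\lambda^{-1/p}\mu^{1-3/p-\varepsilon},$$
which is summable for small $\varepsilon$. ∎

### 3.3. Vertices

In this subsection $z=(k,l)\in\mathbb N^2$ with $k,l\ge2$, and $p=p(z)$. Put $\mathfrak m=x^ky^l/(k!\,l!)$. For $v\in[0,\infty)^2$ put
$$R_v=\{|x|\le2^{-v_1},\ |y|\le2^{-v_2}\},\qquad S_v(u)=2^{v\cdot z}S(2^{-v_1}u_1,2^{-v_2}u_2).$$
By (F2),
$$\lambda^{1/|z|}\mathcal N_p(\lambda S;R_v)=\mu^{1/|z|}\mathcal N_p(\mu S_v),\qquad\mu=\lambda2^{-v\cdot z}.\tag{9}$$

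We first sum over arbitrarily many scales at which $S$ resembles $\mathfrak m$.

**Lemma 9.** *Given $K\ge1$, there are $\eta_0,C>0$ depending only on $k,l,K$ with the following property. Let $w\in[1/K,K]^2$, and suppose $[S_{nw}-\mathfrak m]_{k+l}\le\eta_0$ for $n=0,\dots,n_*$. Then the operator with kernel $e^{i\lambda S}$ restricted to $\Sigma\setminus R_{(n_*+1)w}$ has $L^p$ norm at most $C\lambda^{-1/|z|}$.*

*Proof.* Put $X_n=2^{-nw_1}$ and $Y_n=2^{-nw_2}$. The region is the disjoint union over $n\le n_*$ of the sets
$$\{X_{n+1}<|x|\le X_n,\ |y|\le Y_n\},\qquad\{|x|\le X_{n+1},\ Y_{n+1}<|y|\le Y_n\}.$$
By reflection and transposition it suffices to bound $\sum T_n$, where $T_n$ has kernel $e^{i\lambda S}1_{I_n\times J_n}$, $I_n=(X_{n+1},X_n]$, and $J_n\subset[-Y_n,Y_n]$ is an interval.

On $R_{nw}$ we have
$$\partial_x\partial_y^lS=\frac{x^{k-1}}{(k-1)!}+O(\eta_0X_n^{k-1}).\tag{10}$$
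For small $\eta_0$ this is $\gtrsim X_n^{k-1}$ on $I_n\times J_n$. Let $q\ge p$ be admissible, let $1/r+l/q=1$, and put $\mu_n=\lambda X_n^k$. Theorem C and Hölder's inequality give
$$\|T_n\|_{r\to p}\lesssim(\lambda X_n^{k-1})^{-1/q}X_n^{1/p-1/q}=\lambda^{-1/|z|}\mu_n^{1/|z|-1/q}.\tag{11}$$

Suppose first that $z\ne(2,2)$. Then every $q$ near $k+l$ is admissible and exceeds $p$. Use (11) with $1/q_0=1/|z|-s$ and $1/q_1=1/|z|+s$ for a small $s>0$. The corresponding exponents satisfy $1/r_0+1/r_1=2/p$. Let
$$\mathcal K(t,f)=\inf_{f=f_0+f_1}\big(\|f_0\|_{r_0}+t\|f_1\|_{r_1}\big),\qquad t_n=\mu_n^{-2s}.$$
Then $\|T_nf\|_p\lesssim\lambda^{-1/|z|}t_n^{-1/2}\mathcal K(t_n,f)$. The $I_n$ are disjoint, and $(t_n)$ is geometric with ratio bounded away from $1$. Hence
$$\Big\|\sum_nT_nf\Big\|_p^p\lesssim\lambda^{-p/|z|}\int_0^\infty\big(t^{-1/2}\mathcal K(t,f)\big)^p\frac{dt}t\lesssim\lambda^{-p/|z|}\|f\|_p^p .$$
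The last step is the identity $(L^{r_0},L^{r_1})_{1/2,p}=L^p$; see [BL, Chapter 5].

If $z=(2,2)$, then (11) with $q=4$ gives $\|T_n\|_{2\to2}\lesssim\lambda^{-1/4}$. Let $n'\ge n+2$, $x\in I_n$, $x'\in I_{n'}$ and $y\in J_n$. Integrating (10) gives
$$\partial_y^2S(x,y)-\partial_y^2S(x',y)\gtrsim X_n^2.$$
By van der Corput's lemma the kernel of $T_nT_{n'}^*$ is $O(\lambda^{-1/2}X_n^{-1})$. Hence $\|T_nT_{n'}^*\|\lesssim\lambda^{-1/2}(X_{n'}/X_n)^{1/2}$. Since $T_n^*T_{n'}=0$ for $n\ne n'$, the Cotlar–Stein lemma finishes the proof. ∎

**Proposition 10.** *If $k,l\ge2$, then $z=(k,l)$ is good for $\{z\}$.*

*Proof.* We use induction on $k+l$. Consider the convex cone
$$\mathcal C=\{w:\ w_1\ge0,\ w_1/l\le w_2\le kw_1\}$$
and the finite set
$$\mathcal F=\{\beta\in\mathbb N^2\setminus\{z\}:\ w\cdot\beta\le w\cdot z\text{ for some }w\in\mathcal C\setminus\{0\}\}.$$
Call $\mathcal B\subset\mathcal F$ *blocking* if no $w\in\mathcal C\setminus\{0\}$ satisfies $w\cdot\beta>w\cdot z$ for all $\beta\in\mathcal B$. For example, $\{(k-1,l)\}$ and $\{(k,l-1)\}$ are blocking.

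**Step 1: $z$ is good for every blocking set $\mathcal B$.**

Suppose some $\beta\in\mathcal B$ satisfies $\beta\le z$ coordinatewise. If $\beta\ge(2,2)$, use the induction hypothesis and interpolation. Otherwise, by symmetry, $\beta=(1,j)$ with $j\le l$. Use Lemma 6 if $j<l$, and Lemma 8(a) with $q=k+l$ if $j=l$.

Now suppose there is no such $\beta$. Let $t_-$ be the maximum of $(k-i)/(j-l)$ over $(i,j)\in\mathcal B$ with $i<k$ and $j>l$, or $0$ if there are none. Let $t_+$ be the minimum of $(i-k)/(l-j)$ over $(i,j)\in\mathcal B$ with $i>k$ and $j<l$, or $\infty$ if there are none.

We have $t_-<k$ and $t_+>1/l$. If $t_-<t_+$, we could take $w=(1,t)$ with $t\in(t_-,t_+)\cap[1/l,k]$, and $\mathcal B$ would not be blocking. So $t_-\ge t_+$. This means that $z$ lies on, or vertically above, the open segment joining the two extremal points. Lemma 7 and interpolation show that $z$ is good for $\mathcal B$.

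Fix $N$ larger than $|\beta|$ for all $\beta\in\mathcal F\cup\{z\}$, and large enough for localization with the family of all blocking sets.

**Step 2: there is $\eta>0$ such that (8) holds uniformly for all $S$ with**
$$[S-\mathfrak m]_N\le\eta,\qquad\partial^{(k-1,l)}S(0)=\partial^{(k,l-1)}S(0)=0.\tag{12}$$

Let $\lambda\ge1$ and
$$\Omega=\{v\in\mathcal C:\ 2^{v\cdot z}\le\lambda,\ \ |\partial^\beta S_v(0)|\le\eta\text{ for all }\beta\in\mathcal F\}.$$
Since $\partial^\beta S_v(0)=2^{v\cdot(z-\beta)}\partial^\beta S(0)$, the set $\Omega$ is compact and convex, and it contains $0$.

Let $v\in\Omega$. For $\beta\in\mathbb N^2\setminus\mathcal F$ with $|\beta|\le N$ we have $v\cdot(z-\beta)\le0$, so $|\partial^\beta(S_v-\mathfrak m)|\le\eta$ on $\Sigma$. For $\beta\in\mathcal F$ the same inequality holds at the origin. Descending induction on $|\beta|$ gives
$$[S_v-\mathfrak m]_N\le C_N\eta\qquad(v\in\Omega).\tag{13}$$

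Choose $v\in\Omega$ maximizing $v\cdot z$. If $v\ne0$, put $w=v/v_1$ and $n_*=\lfloor v_1\rfloor$. By convexity $nw\in\Omega$ for $0\le n\le n_*$, and $R_{(n_*+1)w}\subset R_v$. For small $\eta$, (13) and Lemma 9 control the region outside $R_{(n_*+1)w}$. So in all cases it remains only to bound the quantity (9) at this $v$.

If $2^{v\cdot z}=\lambda$, that bound is trivial. Otherwise the set
$$\mathcal B=\{\beta\in\mathcal F:|\partial^\beta S_v(0)|=\eta\}$$
is blocking. If it were not, moving $v$ slightly in a direction given by the definition would stay in $\Omega$ and increase $v\cdot z$. By (13), $|\partial^\beta S_v(u)|\ge\eta/2$ for all $\beta\in\mathcal B$ when $|u|\le c\eta$.

For the remaining points, consider the map
$$G=(\partial^{(k-1,l)}S_v,\ \partial^{(k,l-1)}S_v).$$
It vanishes at $0$, and by (13) its derivative is within $O(\eta)$ of the identity. So $|G(u)|\ge|u|/2$ if $\eta$ is small. When $|u|\ge c\eta$, one component of $G(u)$ therefore has modulus at least $c\eta/4$.

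Thus at every point of $\Sigma$ the derivatives of $S_v$ indexed by some blocking set are bounded below by a fixed constant. Step 1 and localization bound (9).

**Step 3: removing the vanishing condition.**

Suppose only that $[S-\mathfrak m]_N\le\eta'$, with $\eta'$ much smaller than $\eta$. Define $G$ as above with $v=0$. The map $u\mapsto u-G(u)$ is a contraction of $\Sigma$ into $[-\eta',\eta']^2$. So $G$ has a zero $u_0=O(\eta')$. The phase $2^{k+l}S(u_0+u/2)$ satisfies (12). Hence, uniformly in such $S$,
$$\mathcal N_p(\lambda S;\tfrac14\Sigma)\lesssim\lambda^{-1/|z|}.$$

**Step 4: compactness.**

Suppose $z$ is not good for $\{z\}$. Then there are $M$, $\lambda_j$ and $S_j$ with
$$[S_j]_{N+2}\le M,\qquad|\partial^zS_j|\ge1/M,\qquad\lambda_j^{1/|z|}\mathcal N_p(\lambda_jS_j)\to\infty.$$
By (F5) and Arzelà–Ascoli, we may assume $S_j\to S$ in $C^N([-2,2]^2)$. It suffices to find, for each point of $\Sigma$, a rectangular neighbourhood on which the bound $C\lambda^{-1/|z|}$ holds for all large $j$. A finite cover then gives a contradiction.

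Translate the point to $0$, and let $\mathcal B=\{\beta\in\mathcal F:\partial^\beta S(0)\ne0\}$. If $\mathcal B$ is blocking, Step 1 applies on a small square, uniformly for large $j$.

Otherwise choose $w\in\mathcal C\setminus\{0\}$ with $w\cdot\beta>w\cdot z$ for all $\beta\in\mathcal B$, and put $c_0=\partial^zS(0)\ne0$. As $t\to\infty$, the mixed derivative $\partial^\beta(S_{tw}-c_0\mathfrak m)$ tends to $0$ uniformly on $\Sigma$ if $\beta=z$ or $w\cdot\beta>w\cdot z$. Every other $\beta\in\mathbb N^2$ lies in $\mathcal F\setminus\mathcal B$, so that derivative vanishes at the origin. Descending induction gives $[S_{tw}-c_0\mathfrak m]_N\to0$.

Fix a large $t$. Then $[(S_j)_{tw}/c_0-\mathfrak m]_N\le\eta'$ for all large $j$. Step 3 gives the required bound on $\frac14R_{tw}$. ∎

### 3.4. Conclusion

Let $z\in\Gamma(\mathcal A)$ be non-exceptional. The vertices of $\Gamma(\mathcal A)$ belong to $\mathcal A$. Lemma 6 treats interior points, and Lemma 7 treats the relative interiors of compact edges.

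Otherwise $z$ is a vertex $\alpha=(k,l)$, or it lies on an unbounded edge issuing from a vertex $\alpha=(k,l)$. By symmetry assume $k\le l$.

* If $k\ge2$, or $\alpha=(1,1)$, or $k=1$ and $l\ge4$, then $\alpha$ is good. This follows from Proposition 10, Lemma 8(b), or Lemma 8(a) with $q=l+1$, respectively. Hence $z\ge\alpha$ is good.
* If $\alpha=(1,3)$, then $z=(a,3)$ with $a>1$, or $z=(1,b)$ with $b>3$. Lemma 8(a) applies.
* If $\alpha=(1,2)$, then $z=(a,2)$ with $a\ge2$, or $z=(1,b)$ with $b>2$. Lemma 8(a) or 8(c) applies.

This proves Theorem A. ∎
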